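\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{assu}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Xs}{\mathcal{X}}
\newcommand{\Ks}{\mathcal{K}}
\newcommand{\Zs}{\mathcal{Z}}
\newcommand{\Vs}{\mathcal{V}}
\newcommand{\Ws}{\mathcal{W}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Ds}{\mathcal{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[State and parameter estimation from a single experiment]{Joint state and parameter estimation for exactly observable wave equations from a single experiment}
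\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the estimation of the coefficients and the initial state of a wave equation on a closed manifold from one output recorded on a finite time interval. The coefficients are a Riemannian metric and a potential. They range over an arbitrary compact class and are known only on the sensor region. We show that exact observability, which is needed already for estimating the state, suffices for estimating everything at once. One arbitrarily small input determines the metric, the potential and the initial state up to a change of coordinates, with H\"older stability of every exponent below one. We assume no convexity, no absence of conjugate points and no non-degeneracy of the initial state. Error bounds for observer-based output error minimization and a convergence result for a Gauss--Newton iteration follow.

\medskip
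\noindent{\it Keywords: Parameter estimation, identifiability, exact observability, single measurement, output error minimization}

\smallskip
\noindent{\it 2020 AMS subject classification: 35R30, 93B30, 93B07, 58J40}
\end{abstract}

\maketitle

\section{Introduction}

This paper determines when the coefficients and the initial state of a wave equation can be stably recovered from a single experiment of finite duration. The question comes from the observer-based estimators of Moireau \emph{et al.} \cite{MCL} and Aalto \cite{Aalto}. For exactly observable conservative systems and small residuals, Aalto showed that minimizers of an output error functional attract an iteration combining back and forth nudging with Gauss--Newton steps. He left aside identifiability, that is, whether such a minimizer has anything to do with the true parameter. We show that for wave equations, with a suitable input, his observability assumption already settles this. We also allow the parameter to enter the principal part of the equation.

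Let $M$ be a closed connected manifold of dimension $n\ge2$. A \emph{medium} $\theta=(g,q)$ consists of a smooth Riemannian metric and a smooth real potential. Put $P_\theta=-\Delta_g+q$ and $\Box_\theta=\partial_t^2+P_\theta$. The system is
\begin{equation}\label{eq:sys}
\begin{cases}
\Box_\theta u=f\quad\text{on }(0,T)\times M,\\
y=\chi u,\\
(u,u_t)|_{t=0}=z.
\end{cases}
\end{equation}
Here $\chi\in C^\infty(M)$ is real and $\omega:=\{\chi\ne0\}$ is the nonempty sensor region. The input $f$ is known and supported over $\omega$. The unknowns are $\theta$ and $z$. On the state space $\Xs=L^2(M)\times H^{-1}(M)$, the observation operator $C(u,u_t)=\chi u$ is bounded. The generator $A(\theta)$ is skew-adjoint in the natural norm when $P_\theta>0$. Given a noisy output $y$ and a gain $\kappa\ge0$, the cost function of \cite{Aalto}, without its Tikhonov term, is
\begin{equation}\label{eq:cost}
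J(\hat\theta,\zeta)=\int_0^T\norm{y-C\hat z}_{L^2}^2\,dt,\qquad
\begin{cases}
\dot{\hat z}=A(\hat\theta)\hat z+(0,f)+\kappa C^*(y-C\hat z),\\
\hat z(0)=\zeta,
\end{cases}
\end{equation}
where $C^*y=(\chi y,0)$.

A change of coordinates that fixes the sensor region does not affect $y$, so the medium can be recovered only up to such a change. The main result, Theorem~\ref{thm:main}, says that this is the only ambiguity. For every compact class of exactly observable media that agree on $\omega$, there are a time $T$ and one input $f$, as small as we like in any prescribed $C^r$ norm, such that
\[
\norm{\theta_1-\Phi^*\theta_2}_{C^k}+\norm{z_1-\Phi^*z_2}_{\Xs}\lesssim\norm{y_1-y_2}_{L^2}^{\alpha}+\norm{y_1-y_2}_{L^2}
\]
for a suitable diffeomorphism $\Phi$, every $k$ and every $\alpha<1$. The true state $z_1$ ranges over a bounded set of smooth states, and $z_2\in\Xs$ is arbitrary. Conversely, this estimate implies exact observability. When the unknowns are a wave speed and a potential, $\Phi$ is the identity. Section~\ref{sec:oe} gives the consequences for \eqref{eq:cost}.

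The proof uses reflected waves, and no ray transform has to be inverted. The input begins with finitely many narrow pulses. The echo of a pulse is contaminated by echoes from the other points where the returning ray crosses the pulse, and these have the same order as the wanted signal. However, near backscattering they all come from strictly lower spatial frequencies of the medium, so they are small in Sobolev spaces of sufficiently negative order. This controls the medium up to a compact error. The rest of the input removes that error, by a linearized uniqueness theorem for distributional perturbations. Recurrence of the conservative dynamics lets a small input be distinguished from a large unknown state.

The result has limitations. The input and the time $T$ depend on the class, and $T$ is obtained by compactness and is not explicit. Manifolds with boundary are not treated.

Single measurement results go back to Bukhgeim and Klibanov \cite{BK}; see also \cite{IY,BBE,SU13}. They recover scalar coefficients from a known, non-degenerate initial state under a convexity condition. For media at rest, Helin, Lassas and Oksanen \cite{HLO} recover the scattering relation from one distributional source, which gives the metric in geometries where lens rigidity is known. Rakesh and Salo \cite{RS} recover a potential in Euclidean space from two plane waves. With an unknown initial state and no input, the linearized problem is unstable \cite{SU13b}, and the recent stability results \cite{Mor,MZ,CJLTZ} impose both convexity and structural conditions on the unknowns. If \emph{all} inputs are available, the boundary control method gives uniqueness in any geometry \cite{BelKur,KKL,SS}, with log-log stability \cite{BKL}. For such data, H\"older estimates were proved for classes of simple metrics \cite{SU05,BD}, and caustics were studied in \cite{BZ}. Liu and Oksanen \cite{LO} used exact controllability to recover the low frequency part of a wave speed stably.

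Several of our tools have earlier sources. The description of linearized reflection data by Fourier integral operators is due to Beylkin \cite{Bey} and Rakesh \cite{Rak}, and the artifacts caused by multiple crossings are studied in \cite{NS,Stolk}. Making a Fourier integral operator contractive by the choice of a Sobolev weight is familiar from hyperbolic dynamics \cite{FRS}. A linearized boundary control method appears in \cite{OYY}, and our gauge is a variant of Ebin's slice \cite{Ebin}. For interpolation and compactness arguments in stability proofs, see \cite{SU09,AS}.

\section{Background and preliminary results}

\subsection{Observability and unique continuation}

The following assumptions are in force throughout.

\begin{assu}\label{assu}
The a priori classes satisfy:
\begin{itemize}
\item[A1] $\Ks$ is a set of media, compact in the $C^\infty$ topology, and $P_\theta\ge0$ for $\theta\in\Ks$.
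\item[A2] All media in $\Ks$ coincide on $\omega$.
\item[A3] $\Zs$ is a nonempty compact subset of $C^\infty(M)^2$.
\end{itemize}
\end{assu}

A \emph{free wave} is a solution of $\Box_\theta u=0$. We write $u_\theta^f$ for the solution of $\Box_\theta u=f$ that vanishes for large negative $t$. The medium $\theta$ is \emph{exactly observable} if, for some $T$, all free waves satisfy $\norm{z}_{\Xs}\lesssim\norm{\chi u}_{L^2((0,T)\times M)}$. Besides the calculus of Fourier integral operators \cite{Dui,Hor}, we use three known results.

\begin{itemize}
\item[(R1)] If every unit speed geodesic meets $\omega$ during $(0,T)$, then $\theta$ is exactly observable at time $T$. Conversely, exact observability implies that every geodesic meets $\omega$ \cite{RT,BLR,BG}.
\item[(R2)] If a free wave vanishes on $(-\tau,\tau)\times O$, with $O$ open, then it vanishes where $\dist(x,O)<\tau-|t|$ \cite{Tat,KKL}. By mollification in $t$, this holds for distributions too.
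\item[(R3)] If $O$ is open and nonempty, and $u_{\theta_1}^f=u_{\theta_2}^f$ on $\R\times O$ for all $f\in C_c^\infty(\R\times O)$, then $\theta_1=\Psi^*\theta_2$ for a diffeomorphism $\Psi$ that is the identity on $O$ \cite[Theorem~1.1]{SS}.
\end{itemize}

\subsection{Preliminary results}\label{sec:prel}

Suppose that all media in $\Ks$ are exactly observable. By (R1) and compactness, there are a time $T_c$ and open sets $\omega_0\Subset\omega'\Subset\omega_1\Subset\omega$ such that every geodesic of every metric in $\Ks$ meets $\omega_0$ during $(0,T_c)$. The set $\omega_0$ can be taken to contain any given compact subset of $\omega$. Discarding the other components, we assume that each component of $\omega$ meets $\omega_0$. Put $M'=M\setminus\overline{\omega'}$.

Call a medium \emph{admissible} if $P_\theta\ge0$, it agrees on $\omega_1$ with the media in $\Ks$, and its geodesics meet $\omega_0$ during $(0,T_c)$. Constants hidden in $\lesssim$ are uniform over compact sets of admissible media. They may depend on Sobolev indices and on the time interval.

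\begin{lma}\label{lma:ctrl}
Let $\theta$ be admissible. Then free waves satisfy
\begin{equation}\label{eq:obs}
\norm{z}_{\Xs}\lesssim\norm{u}_{L^2((0,T_c)\times\omega_0)}.
\end{equation}
Moreover, there are linear maps
\[
\Ws:C_c^\infty(\R\times M)\to C_c^\infty(\R;H^2(M)),\qquad \Hs:C_c^\infty(\R\times M)\to C_c^\infty(\R;L^2(\omega_0)),
\]
commuting with time translations, such that $\Box_\theta\Ws F=F+\Hs F$. If $F$ is supported in $t'\le t\le t''$, then $\Ws F$ is supported in $t'-T_c\le t\le t''$, and
\begin{equation}\label{eq:W}
\norm{\Ws F}_{H^k(\R\times M')}+\norm{\partial_t^k\Hs F}_{L^2}\lesssim\norm{F}_{H^k}.
\end{equation}
\end{lma}

\begin{proof}
For a fixed medium, \eqref{eq:obs} is (R1) with a cutoff supported in $\omega_0$. The proof by Egorov's theorem and G{\aa}rding's inequality (see \cite{LL}) first gives \eqref{eq:obs} with the additional term $\norm{z}_{H^{-1}\times H^{-2}}$ on the right. The constant there depends only on finitely many derivatives of $\theta$ and on a lower bound for the geodesic averages of the cutoff, so it is uniform. If \eqref{eq:obs} were not uniform, we would find $\theta_j\to\theta$ and unit vectors $z_j$ whose observations tend to zero. By the weaker inequality, a weak limit of $z_j$ would be a nonzero unobservable state for $\theta$, which is impossible.

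By duality, the equation is exactly controllable in $H^1\times L^2$ with controls in $L^2((0,T_c)\times\omega_0)$, by a uniformly bounded linear control map. For $\phi\in L^2(M)$, steer the system from rest at time $-T_c$ to the state $(0,-\phi)$ at time $0$. Extend the trajectory $k_\phi$ and the control $c_\phi$ by zero. Then $\Box_\theta k_\phi=c_\phi+\delta(t)\phi$. Set
\[
\Ws F=\int k_{F(\tau)}(\cdot-\tau)\,d\tau,\qquad \Hs F=\int c_{F(\tau)}(\cdot-\tau)\,d\tau .
\]
These maps commute with $\partial_t$, so $\norm{\partial_t^j\Ws F}_{L^2H^1}+\norm{\partial_t^j\Hs F}_{L^2}\lesssim\norm{\partial_t^jF}_{L^2}$. The spatial derivatives follow by induction from elliptic regularity, since $P_\theta\Ws F=F-\partial_t^2\Ws F$ outside $\omega_0$.
\end{proof}

To eliminate the unknown initial states, we use the test functions
\[
\Vs_\theta:=\{v\in C_c^\infty(\R;H^2(M)):\ \Box_\theta v=0\text{ outside }\R\times\omega_0\}.
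\]
They are smooth outside $\overline{\omega_0}$, and $\Vs_\theta$ is invariant under $\partial_t$ and time translations. For admissible media, define
\[
\mathfrak b_\theta(u,v)=\iint\big(-u_tv_t+\langle du,dv\rangle_g+quv\big)\,dV_g\,dt,\qquad B_{\theta_1,\theta_2}=\mathfrak b_{\theta_1}-\mathfrak b_{\theta_2}.
\]
Let $u_i\in L^2$ solve $\Box_{\theta_i}u_i=f$ for $i=1,2$, with $f$ supported over $\omega_0$ and with any initial states. If $v\in\Vs_{\theta_2}$ is supported in the time interval where the equations hold, then $\mathfrak b_{\theta_1}(u_1,v)=\mathfrak b_{\theta_2}(u_2,v)$. Hence
\begin{equation}\label{eq:id}
B_{\theta_1,\theta_2}(u_1,v)=\int_\R\int_{\omega_0}(u_2-u_1)\,\Box_{\theta_2}v\,dV_{g_2}\,dt .
\end{equation}

With respect to a fixed volume $dV$, the form $B_{\theta_1,\theta_2}$ is of the type
\begin{equation}\label{eq:form}
B(u,v)=\iint\big(-\rho\,u_tv_t+a(du,dv)+b\,uv\big)\,dV\,dt,
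\end{equation}
with coefficients that are independent of $t$ and vanish on $\omega_1$. By the mean value formula, the coefficients are obtained from $(h,p)=\theta_1-\theta_2$ by linear bundle maps that depend smoothly on the two media, and $p$ enters only $b$. When both media tend to $\theta$, these maps tend to those of the derivative $\dot B$ of $\mathfrak b_\theta$ in the direction $(h,p)$. With respect to $dV_g$, the coefficients of $\dot B$ are
\begin{equation}\label{eq:lin}
\rho=\tfrac12\tr h,\qquad a=\tfrac12(\tr h)g-h,\qquad b=p+\tfrac12q\tr h,
\end{equation}
where $g$ is used to raise indices. For integers $s\ge0$ we write
\[
|(h,p)|_{-s}=\norm{h}_{H^{-s}}+\norm{p}_{H^{-s-2}},\qquad |B|_{-s}=\norm{(\rho,a)}_{H^{-s}}+\norm{b}_{H^{-s-2}}.
\]
Thus $|B_{\theta_1,\theta_2}|_{-s}\lesssim|\theta_1-\theta_2|_{-s}$. The next lemma shows that \eqref{eq:form} makes sense even when both the coefficients and the wave are rough.

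\begin{lma}\label{lma:prod}
Let $B$ be of the type \eqref{eq:form}, with coefficients vanishing on $\omega_1$. Let $u\in L^2(I\times M)$ solve $\Box_\theta u=0$ outside $\overline{\omega_0}$, and let $v$ be supported in a fixed compact subinterval of the open interval $I$. Then
\[
|B(u,v)|\lesssim|B|_{-s}\,\norm{u}_{L^2(I\times M)}\norm{v}_{H^{s+n+3}(I\times M')}.
\]
\end{lma}

\begin{proof}
For $\beta\in C_c^\infty(I)$ we have $P_\theta(\beta u)=-\partial_t^2(\beta u)+2\partial_t(\beta'u)-\beta''u$ outside $\overline{\omega_0}$. Induction and elliptic regularity give $\beta u\in H^{-2k}(\R;H^{2k}(M'))$ for every $k$, with norm controlled by $\norm{u}_{L^2}$.

We must bound $\int uv\,dt$ in $H^{s+2}(M')$, and $\int uv_{tt}\,dt$ and $\int du\otimes dv\,dt$ in $H^s(M')$. Apply Leibniz' rule. A factor $\partial_x^ju$ lies in $H_t^{-j-1}L_x^2$, and we estimate the corresponding derivative of $v$ in $H_t^{j+1}H_x^n\subset L_x^\infty H_t^{j+1}$. At most $s+n+3$ derivatives of $v$ are used.
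\end{proof}

\section{Linearized parameter estimation}

The compactness argument in Section~\ref{sec:main} produces perturbations of the medium that are only distributions. We show here that such a perturbation is invisible only if it is an infinitesimal change of coordinates, $\Lie_W\theta=(\Lie_Wg,Wq)$.

\begin{thm}\label{thm:lin}
Let $\theta$ be admissible and let $\dot\theta=(h,p)$ be a distribution vanishing on $\omega_1$. Suppose that $\dot B(u_\theta^f,v)=0$ for all compactly supported $f\in L^2(\R\times\omega_0)$ and all $v\in\Vs_\theta$. Then $\dot\theta=\Lie_W\theta$ for a distributional vector field $W$ vanishing on $\omega_0$.
\end{thm}

\begin{proof}
We drop the subscript $\theta$. Let $\dot P:C^\infty(M)\to\mathscr D'(M)$ be the derivative of $P$ in the direction $\dot\theta$. It is a differential operator with distributional coefficients. We shall write it as a commutator with $P$ and then identify the commuting operator.

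{\bf Part 1: The commutator.}
Let $u$ be smooth with $\Box u\in C_c^\infty(\R\times\omega_0)$. By exact controllability, $u$ agrees with some $u^f$ on any given half-line $t>t'$. Hence $\dot B(u,v)=0$ for $v\in\Vs$. Using Lemmas~\ref{lma:ctrl} and~\ref{lma:prod}, define a distribution $\dot u$ on $\R\times M$ by
\[
\langle\dot u,F\rangle=-\dot B(u,\Ws F).
\]
If $F$ is supported over $\omega_0$, then $\Ws F\in\Vs$, so $\dot u=0$ on $\R\times\omega_0$. If $v\in C_c^\infty(\R\times M)$, then $v-\Ws\Box v\in\Vs$. Therefore $\langle\dot u,\Box v\rangle=-\dot B(u,v)=-\langle\dot Pu,v\rangle$, that is, $\Box\dot u=-\dot Pu$. The map $u\mapsto\dot u$ commutes with $\partial_t$, so $\dot u$ is smooth in $t$ with values in a fixed Sobolev space.

For $\phi\in C^\infty(M)$, take $u=\cos(t\sqrt P)\phi$ and set $X\phi=\dot u(0)$. Then $X:C^\infty\to\mathscr D'$ is continuous, and $X\phi=0$ on $\omega_0$. The equation for $\dot u$ at $t=0$ reads
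\begin{equation}\label{eq:comm}
XP-PX=\dot P .
\end{equation}

We claim that $X\phi=0$ when $\phi\in C_c^\infty(\omega_0)$. Choose $\tau>0$ so that $u(t)$ is supported in $\omega_0$ for $|t|\le2\tau$. Let $w=\beta(t)u$, where $\beta=0$ for $t\le-2\tau$ and $\beta=1$ for $t\ge-\tau$. Then $\dot w$ is a free wave for $t<2\tau$, and $\dot u-\dot w$ is a free wave for $t>-\tau$. Both vanish over $\omega_0$. By \eqref{eq:obs}, applied after mollification in $t$, they vanish on these half-lines. Thus $\dot u(0)=0$.

{\bf Part 2: Locality.}
By Part 1, both $Y=X$ and its transpose $Y=X^t$ have two properties: the commutator $[P,Y]$ is a differential operator, and $Y\phi=0$ on $\omega_0$ for all $\phi$.

Let $x_0\in\omega_0$ and let $\phi$ vanish on the ball of radius $\tau$ about $x_0$. Then $u=\cos(t\sqrt P)\phi$ vanishes in the double cone $\dist(x,x_0)<\tau-|t|$. In this cone $\Box Yu=[P,Y]u=0$. By finite speed of propagation, $Yu$ agrees there with the free wave $\cos(t\sqrt P)Y\phi$. This free wave therefore vanishes in the part of the cone lying over $\omega_0$. By (R2), applied to small balls about $x_0$, we get $Y\phi=0$ on the ball of radius $\tau$.

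Applying this to $X$ and $X^t$, we see that every point $(x,x')$ in the support of the kernel of $X$ satisfies $\dist(x,\cdot)=\dist(x',\cdot)$ on $\omega_0$. At a point of $\omega_0$ where this function is differentiable, its value and gradient determine the endpoint of the minimizing geodesic. So $x=x'$. A kernel supported on the diagonal is that of a differential operator of finite order with distributional coefficients. The coefficients of $X$ vanish on $\omega_0$.

{\bf Part 3: The order.}
Suppose that $X$ has order $m\ge2$. Since $\dot P$ has order at most two, the terms of order $m+1$ in \eqref{eq:comm} show that the principal symbol of $X$ Poisson commutes with $|\xi|_g^2$. It is thus a distribution invariant under the geodesic flow. It vanishes over $\omega_0$, which every geodesic meets, so it is zero. Hence $X=W+c$, with a vector field $W$ and a scalar $c$, both vanishing on $\omega_0$.

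The derivative of $P$ in the direction $\Lie_W\theta$ is $[W,P]$. By \eqref{eq:comm}, its derivative in the direction $\dot\theta-\Lie_W\theta$ is $[c,P]=2\nabla c\cdot\nabla+\Delta_gc$. The second order terms give $h=\Lie_Wg$. The first order terms then give $dc=0$, so $c=0$. Finally $p=Wq$.
\end{proof}

\section{Joint state and parameter estimation}\label{sec:main}

We can now state the main result. Below, $u_i$ and $y_i$ denote the solution and the output of \eqref{eq:sys} for $(\theta_i,z_i)$, with the same input.

\begin{thm}\label{thm:main}
Under Assumption~\ref{assu}, the following are equivalent.
\begin{itemize}
\item[(i)] Every medium in $\Ks$ is exactly observable.
\item[(ii)] For every $r\in\mathbb N$ and $\delta>0$, there are a time $T$, an input $f\in C_c^r((0,T)\times\omega)$ with $\norm{f}_{C^r}\le\delta$, an integer $s$ and a compact set $\Ds$ of smooth diffeomorphisms of $M$ with the following property. Let $\theta_1,\theta_2\in\Ks$, $z_1\in\Zs$, $z_2\in\Xs$ and $\eps=\norm{y_1-y_2}_{L^2((0,T)\times M)}$. Then some $\Phi\in\Ds$ satisfies
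\begin{align}
|\theta_1-\Phi^*\theta_2|_{-s}&\le L\eps,\label{eq:lip}\\
\norm{\theta_1-\Phi^*\theta_2}_{C^k}+\norm{z_1-\Phi^*z_2}_{\Xs}&\le L_{k,\alpha}(\eps^\alpha+\eps)\label{eq:hol}
\end{align}
for all $k\in\mathbb N$ and $\alpha\in(0,1)$. The constants do not depend on $\theta_1,\theta_2,z_1,z_2$.
\end{itemize}
In (ii), the diffeomorphisms can be taken to fix every point of the spatial support of $f$ and of any prescribed compact subset of $\omega$. If the metrics in $\Ks$ are conformal to one another, one can take $\Ds=\{\mathrm{Id}\}$.
\end{thm}

Until the proof of the theorem, we assume (i) and use the notation of Section~\ref{sec:prel}. We first fix the coordinates and then construct the input.

\subsection{The choice of coordinates}

Let $\mathcal I$ be the set of diffeomorphisms $\Psi$ that are the identity on $\omega$ and satisfy $\Psi^*\theta_2=\theta_1$ for some $\theta_1,\theta_2\in\Ks$. It is compact: the first derivatives of these isometries and of their inverses are bounded, and the transformation law of the Christoffel symbols bounds the higher ones. Put $\Ks'=\{\Psi^*\theta:\Psi\in\mathcal I,\ \theta\in\Ks\}$.

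For a small vector field $V$, let $\Phi_V(x)=\exp_xV(x)$, using a fixed metric. Fix $\mu\in C_c^\infty(\omega)$ with $\mu\ge0$ and $\mu=1$ on $\omega_1$.

\begin{lma}\label{lma:gauge}
For $(\theta_1,\theta_2)\in\Ks\times\Ks'$ close to the diagonal, there is a smooth vector field $V$, depending continuously on the pair and zero on the diagonal, such that
\begin{equation}\label{eq:gauge}
\dv_{g_1}h^\circ+\mu V=0,\qquad h^\circ:=g_1-\Phi_V^*g_2 .
\end{equation}
For every compact $K\subset\omega$, pairs close enough to the diagonal satisfy
\begin{equation}\label{eq:V}
\norm{V}_{C^k(K)}\lesssim\norm{h^\circ}_{H^{-l}}\qquad\text{for all }k,l.
\end{equation}
\end{lma}

\begin{proof}
On the diagonal, the linearization of \eqref{eq:gauge} at $V=0$ is the elliptic self-adjoint operator $V\mapsto-\dv\Lie_Vg_1+\mu V$. Its quadratic form is $\frac12\norm{\Lie_Vg_1}^2+\int\mu|V|^2$. A Killing field vanishing on an open set is zero, so the operator is invertible. The implicit function theorem in $C^{2,1/2}$ and Schauder estimates give $V$, with continuous dependence in $C^\infty$.

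On $\omega_1$ we have $V=-\dv h^\circ$, so $\norm{V}_{H^{-l-1}(\omega_1)}\lesssim\norm{h^\circ}_{H^{-l}}$. Let $K'\subset\omega$ be compact, and let $V$ be so small that $\Phi_V(K')\subset\omega$. On $K'$, the map $\Phi_V$ is an isometry from $g_1-h^\circ$ to $g_1$, because $g_1=g_2$ on $\omega$. Write the transformation law of the Christoffel symbols for $\Phi_V$ and subtract the one for the identity map. For $Y=(V,\nabla V)$ this gives
\[
\nabla Y=\mathcal A\,Y+\mathcal B\,(h^\circ,\nabla h^\circ),
\]
where $\mathcal A$ and $\mathcal B$ are linear bundle maps bounded in $C^\infty$.

Every point of $\omega$ has a neighbourhood that is the image of a ball in $\omega_1$ under the flow of a vector field compactly supported in $\omega$. Integrate the last equation along this flow. Pull-backs and multiplications by smooth functions are bounded on all Sobolev spaces. So the $H^{-l-2}$ norm of $V$ near $K$ is controlled by $\norm{h^\circ}_{H^{-l}}$.

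Finally, both $V$ and $0$ solve \eqref{eq:gauge} near $K$. Hence $V$ solves there a homogeneous linear elliptic system with coefficients bounded in $C^\infty$. Interior regularity gives \eqref{eq:V}.
\end{proof}

Let $\Ds$ consist of all maps $\Psi\circ\Phi_{(1-\mu)V}$, where $\Psi\in\mathcal I$ and $V$ comes from a pair in a fixed small closed neighbourhood of the diagonal. This set is compact and contains the identity, and its members fix $\omega_1$ pointwise. Therefore $\Ks^\sharp=\{\Phi^*\theta:\Phi\in\Ds,\ \theta\in\Ks\}$ is a compact set of admissible media. Note that $\Phi^*u_2$ solves \eqref{eq:sys} for $(\Phi^*\theta_2,\Phi^*z_2)$ with the same input, and equals $u_2$ over $\omega_1$.

\subsection{The input}

The first part of the input controls the high frequencies of the medium.

\begin{lma}\label{lma:high}
There are a time $T_0$, an input $f_0\in C_c^r((0,T_0)\times\omega_0)$ with $\norm{f_0}_{C^r}\le\delta$, and an integer $s$ with the following property. If $(\theta_1,\theta_2)\in\Ks\times\Ks^\sharp$ is close to the diagonal, $z_1\in\Zs$, $z_2\in\Xs$ and $f=f_0$ on $(0,T_0)$, then
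\begin{equation}\label{eq:high}
|\theta_1-\theta_2|_{-s}\lesssim\norm{u_1-u_2}_{L^2((0,T_0)\times\omega_0)}+\norm{\dv_{g_1}(g_1-g_2)}_{H^{-s-1}}+|\theta_1-\theta_2|_{-s-1}.
\end{equation}
The divergence term can be omitted if $g_1$ and $g_2$ are conformal.
\end{lma}

This is the microlocal part of the argument, and it is proved in Appendix~\ref{app}. From now on $s$ is fixed.

The second part of the input consists of small smooth pulses separated by long pauses. Choose a countable subset of $C_c^\infty(\R\times\omega_0)$ whose members supported in $I\times\omega_0$ are dense in $L^2(I\times\omega_0)$, for each bounded open interval $I$. Let $f_1,f_2,\dots$ be a sequence in which each member occurs infinitely often, with $f_m$ supported in $|t|<m$. Choose $c_m>0$ with $c_m\norm{f_m}_{C^r}\le\delta$. The input is
\begin{equation}\label{eq:input}
f=f_0+\sum_{m\ge1}c_mf_m(\cdot-t_m),
\end{equation}
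and it will be stopped at one of the times $T_m:=t_m+m$.

The times $t_m$ are chosen inductively. Let $u^\circ$ be the solution for $(\theta,z)\in\Ks\times\Zs$ with the input switched off after $T_{m-1}$. The energies of $u^\circ$ and $u_t^\circ$ are conserved after that time. So the vectors $(P_\theta^{1/2}u^\circ,u_t^\circ)(t)$, $t\ge T_{m-1}$, are bounded in $H^1\times H^1$, uniformly in $\theta$ and $z$. By Rellich's theorem there is a number $K_m$, independent of $\theta$ and $z$, such that among any $K_m+1$ of these vectors two are within $c_m/m$ in $L^2(dV_g)^2$. Set
\[
t_m=T_{m-1}+2m(K_m+1).
\]
Apply this to the times $t_m-2mk$, $0\le k\le K_m$, and use conservation of energy for the difference of two translates of $u^\circ$. We obtain $\tau\in[2m,2mK_m]$, depending on $\theta$ and $z$, such that $\norm{u_t^\circ(t)-u_t^\circ(t-\tau)}_{L^2}\le c_m/m$ for $|t-t_m|<m$. For the actual solution $u$, this means that
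\begin{equation}\label{eq:rec}
c_m^{-1}\big(u_t(t_m+t)-u_t(t_m-\tau+t)\big)=\partial_tu_\theta^{f_m}(t)+R_m(t),\qquad|t|<m,
\end{equation}
where $R_m$ is a free wave with $\norm{R_m(t)}_{L^2}\le1/m$.

\begin{lma}\label{lma:limit}
Let $\theta_1^j\to\theta_1$ in $\Ks$ and $\theta_2^j\to\theta_2$ in $\Ks^\sharp$. Let $z_1^j\in\Zs$ and $z_2^j\in\Xs$. For the input \eqref{eq:input}, put
\[
\eps_j=\norm{u_1^j-u_2^j}_{L^2((0,T_j)\times\omega_0)}.
\]
Suppose that $\lambda_j>0$, that $\eps_j/\lambda_j\to0$, and that the forms $B_j=\lambda_j^{-1}B_{\theta_1^j,\theta_2^j}$ are bounded in $|\cdot|_{-s}$ and converge weakly to $B$. Then $B(u_{\theta_1}^F,v)=0$ for all compactly supported $F\in L^2(\R\times\omega_0)$ and all $v\in\Vs_{\theta_2}$.
\end{lma}

\begin{proof}
Fix $v\in\Vs_{\theta_2}$. The functions $G_j=(\Box_{\theta_2^j}-\Box_{\theta_2})v$ vanish over $\omega_1$, and they tend to zero in $C_c^\infty(\R\times M)$. Let $\Ws_j$ be the map of Lemma~\ref{lma:ctrl} for $\theta_2^j$, and put $v_j=v-\Ws_jG_j\in\Vs_{\theta_2^j}$. By \eqref{eq:W}, $v_j\to v$ in every $H^k(\R\times M')$, and $\partial_t\Box_{\theta_2^j}v_j$ is bounded in $L^2$.

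Let $F$ belong to the countable set. Take $m$ with $f_m=F$ so large that all $v_j$ are supported in $|t|<m$. For $j\ge m$, apply \eqref{eq:id} to the translates of $\partial_tv_j$ by $t_m$ and by $t_m-\tau$, and subtract. By \eqref{eq:rec} and Lemma~\ref{lma:prod},
\[
\big|B_j(\partial_tu_{\theta_1^j}^F,v_j)\big|\lesssim\frac{\eps_j}{c_m\lambda_j}+\frac1m,
\]
with a constant independent of $j$ and $m$. The waves $u_{\theta_1^j}^F$ converge in $C^\infty$ on bounded time intervals. Let $j\to\infty$ and then $m\to\infty$. This gives $B(\partial_tu_{\theta_1}^F,v)=0$ for all $v\in\Vs_{\theta_2}$.

Consequently $B(u_{\theta_1}^F,v(\cdot-t))$ is independent of $t$. It vanishes for large negative $t$, so it is zero. Lemma~\ref{lma:prod} and density extend this to all $F$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (ii). Fix $\theta_1=\theta_2\in\Ks$ and $z_1\in\Zs$, and take $z_2=z_1+\zeta$. If the free wave with initial state $\zeta$ has output of norm at most one, then \eqref{eq:hol} and the compactness of $\Ds$ bound $\norm{\zeta}_{\Xs}$. This is (i).

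Now assume (i). We claim that \eqref{eq:lip} holds for the input \eqref{eq:input} and some $T=T_j$, even with $\eps$ replaced by $\norm{u_1-u_2}_{L^2((0,T)\times\omega_0)}\lesssim\eps$. If not, there are sequences as in Lemma~\ref{lma:limit}, with $\theta_2^j\in\Ks$, such that
\begin{equation}\label{eq:contra}
\min_{\Phi\in\Ds}|\theta_1^j-\Phi^*\theta_2^j|_{-s}>j\eps_j .
\end{equation}
In particular $\eps_j\to0$. We pass to subsequences without comment.

{\bf Part 1: The two limits are isometric.}
Lemma~\ref{lma:limit} with $\lambda_j=1$, together with \eqref{eq:id}, gives
\[
\iint(u_{\theta_2}^F-u_{\theta_1}^F)\,\Box_{\theta_2}v\,dV_{g_2}\,dt=0,\qquad v\in\Vs_{\theta_2}.
\]
Given $G\in C_c^\infty(\R\times\omega_0)$, solve $\Box_{\theta_2}v'=G$ backward from rest. Let $\beta(t)$ vanish for large negative $t$ and equal one on a half-line containing the time supports of $F$ and $G$. Then $v=\beta v'-\Ws([\Box_{\theta_2},\beta]v')$ belongs to $\Vs_{\theta_2}$, and $\Box_{\theta_2}v=G$ on that half-line. Hence $u_{\theta_1}^F=u_{\theta_2}^F$ on $\R\times\omega_0$.

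By (R3), $\theta_1=\Psi^*\theta_2$ with $\Psi=\mathrm{Id}$ on $\omega_0$. On each component of $\omega$, the maps $\Psi$ and $\mathrm{Id}$ are local isometries from $g_1$ to $g_2$ that agree on an open set. So they coincide there, and $\Psi\in\mathcal I$.

{\bf Part 2: The normalized differences have a nonzero limit.}
Both $\theta_1^j$ and $\Psi^*\theta_2^j$ tend to $\theta:=\theta_1=(g,q)$. Let $V_j$ be given by Lemma~\ref{lma:gauge} for this pair, and put
\[
\theta_j^\circ=\Phi_{V_j}^*\Psi^*\theta_2^j,\qquad\theta_j'=\Phi_{(1-\mu)V_j}^*\Psi^*\theta_2^j,\qquad\lambda_j=|\theta_1^j-\theta_j^\circ|_{-s}.
\]
The difference $\theta_j'-\theta_j^\circ$ is supported in $\supp\mu$. By \eqref{eq:V},
\begin{equation}\label{eq:small}
\norm{\theta_j'-\theta_j^\circ}_{C^k}+\norm{\mu V_j}_{C^k}\lesssim|\theta_1^j-\theta_j^\circ|_{-s-1}\qquad\text{for every }k.
\end{equation}
Thus $|\theta_1^j-\theta_j'|_{-s}\lesssim\lambda_j$. By \eqref{eq:contra}, $\lambda_j>0$ and $\eps_j/\lambda_j\to0$.

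Apply Lemma~\ref{lma:high} to $(\theta_1^j,\theta_j')$, and bound the divergence term by \eqref{eq:gauge} and \eqref{eq:small}. The result is
\[
\lambda_j\lesssim\eps_j+|\theta_1^j-\theta_j^\circ|_{-s-1}.
\]
By Rellich's theorem, $(\theta_1^j-\theta_j^\circ)/\lambda_j$ has a weak limit $\dot\theta^\circ\ne0$. By \eqref{eq:V}, we may also assume that $V_j/\lambda_j\to V$ in $C^\infty(\omega)$. Then $(\theta_1^j-\theta_j')/\lambda_j$ converges weakly to
\[
\dot\theta=\dot\theta^\circ+\Lie_{\mu V}\theta,
\]
which vanishes on $\omega_1$.

{\bf Part 3: The limit is zero.}
Lemma~\ref{lma:limit}, applied to $(\theta_1^j,\theta_j')$ and $\lambda_j$, shows that $\dot\theta$ satisfies the hypothesis of Theorem~\ref{thm:lin}. Hence $\dot\theta=\Lie_W\theta$ with $W=0$ on $\omega_0$. So $\dot\theta^\circ=-\Lie_Z\theta$, where $Z=\mu V-W$.

On $\omega$ the media $\theta_1^j$ and $\Psi^*\theta_2^j$ coincide, so $\dot\theta^\circ=-\Lie_V\theta$ there. Thus $Z-V$ is a Killing field on $\omega$ that vanishes on $\omega_0$. It follows that $Z=V$ on $\omega$. The limit of \eqref{eq:gauge} now reads
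\[
-\dv\Lie_Zg+\mu Z=0 .
\]
This operator is elliptic and invertible, so $Z=0$ and $\dot\theta^\circ=0$. This contradicts Part 2 and proves \eqref{eq:lip}.

{\bf Part 4: The strong norms and the state.}
Put $\theta'=\Phi^*\theta_2$. The differences $\theta_1-\theta'$ are bounded in $C^\infty$, so interpolation with \eqref{eq:lip} gives $\norm{\theta_1-\theta'}_{C^k}\lesssim\eps^\alpha$. The function $d=u_1-\Phi^*u_2$ satisfies $\Box_{\theta'}d=(P_{\theta'}-P_{\theta_1})u_1$, and $u_1$ is bounded in $C([0,T];H^1)$. Duhamel's formula and \eqref{eq:obs} give
\[
\norm{z_1-\Phi^*z_2}_{\Xs}\lesssim\eps+\norm{\theta_1-\theta'}_{C^2}.
\]
This proves \eqref{eq:hol}.

{\bf Part 5: Conformal metrics.}
We repeat the argument with $\Ds=\{\mathrm{Id}\}$. Recall that, for $n\ge2$, a conformal diffeomorphism equal to the identity on an open set is the identity, and a conformal Killing field vanishing on an open set is zero \cite{Kob}. So $\Psi=\mathrm{Id}$ in Part 1. In Part 2 we take $V_j=0$ and use Lemma~\ref{lma:high} without the divergence term. The metric component of $\dot\theta\ne0$ is then a multiple of $g$. Hence $W$ is a conformal Killing field, and it is smooth by ellipticity. Thus $W=0$, which is again a contradiction.
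\end{proof}

\begin{rmk}
Some input is needed in general, since $f=0$ and $z_1=0$ give $y_1=0$ for every medium. On the other hand, the size of the input is unrelated to the size of the unknown state. A weak input is compensated by a longer experiment and larger constants.
\end{rmk}

\section{Output error minimization}\label{sec:oe}

Assume (i), and let $f$ and $T$ be given by Theorem~\ref{thm:main}. Suppose that the true pair is $(\theta,z)\in\Ks\times\Zs$. The state equation may be perturbed by a modeling error in $L^1(0,T;\Xs)$, and the output by noise in $L^2$. Let $\sigma\le1$ bound the norms of both perturbations. The first result shows that minimizing \eqref{eq:cost} recovers the true pair, for every gain and with no prior on the estimated initial state.

\begin{thm}
Fix $\kappa\ge0$. Suppose that $(\hat\theta,\zeta)\in\Ks\times\Xs$ satisfies $J(\hat\theta,\zeta)\le J(\theta,z)$, as every minimizer does. Then some $\Phi\in\Ds$ satisfies
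\[
\norm{\theta-\Phi^*\hat\theta}_{C^k}+\norm{z-\Phi^*\zeta}_{\Xs}\lesssim\sigma^\alpha\qquad\text{for all }k\in\mathbb N,\ \alpha\in(0,1).
\]
\end{thm}

\begin{proof}
Let $G(\theta,z)$ denote the unperturbed output of \eqref{eq:sys}. By Duhamel's formula, $\norm{y-G(\theta,z)}\lesssim\sigma$. At the true pair, the observer differs from the unperturbed trajectory by the response of $A(\theta)-\kappa C^*C$ to $\kappa C^*(y-G(\theta,z))$. Hence $J(\theta,z)\lesssim\sigma^2$.

At $(\hat\theta,\zeta)$, the feedback term in \eqref{eq:cost} is therefore $O(\sigma)$ in $L^2(0,T;\Xs)$. Removing it changes the observer output by $O(\sigma)$. So $\norm{G(\hat\theta,\zeta)-G(\theta,z)}\lesssim\sigma$, and \eqref{eq:hol} applies.
\end{proof}

Next, suppose that the metrics in $\Ks$ are conformal, so that the unknowns are a wave speed, a potential and the state. For $x=(\theta,z)$, put $\norm{x}=\norm{\theta}_{C^2}+\norm{z}_{H^1\times L^2}$. There is a constant $L'$ such that, on $\Ks\times\Zs$,
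\begin{equation}\label{eq:taylor}
\norm{G(x')-G(x)-G'(x)(x'-x)}_{L^2}\le L'\norm{x'-x}^2 .
\end{equation}
Indeed, the solutions are bounded in $C([0,T];H^2)$, so their difference $d$ is $O(\norm{x'-x})$ in $C([0,T];H^1)$. The Taylor remainder has zero initial state and solves the wave equation with the source $-(P'-P)d-(P'-P-\dot P)u$, which is $O(\norm{x'-x}^2)$ in $H^{-1}$. We use the Gauss--Newton step in the modified form of Nesterov \cite{Nes}:
\begin{equation}\label{eq:GN}
x_{k+1}\in\operatorname*{arg\,min}_{x'\in\Ks\times\Zs}\ \norm{y-G(x_k)-G'(x_k)(x'-x_k)}_{L^2}+L'\norm{x'-x_k}^2 .
\end{equation}

\begin{thm}
Let $x$ be the true pair, let $\alpha\in(\frac12,1)$, and put $\varrho_k=\norm{y-G(x_k)}_{L^2}+\sigma$. There is $\varrho_*>0$, independent of $x$, such that $\varrho_0\le\varrho_*$ implies
\[
\varrho_{k+1}\lesssim\sigma+\varrho_k^{2\alpha},\qquad\norm{x_k-x}\lesssim\varrho_k^\alpha,\qquad\limsup_{k\to\infty}\norm{x_k-x}\lesssim\sigma^\alpha .
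\]
There is a finite list of starting points, independent of $x$, one of which satisfies $\varrho_0\le\varrho_*$ whenever $\sigma$ is small enough.
\end{thm}

\begin{proof}
The second bound follows from \eqref{eq:hol} with $\Phi=\mathrm{Id}$ and interpolation in $\Zs$. Use \eqref{eq:taylor} at $x_{k+1}$, compare with $x'=x$ in \eqref{eq:GN}, and use \eqref{eq:taylor} again. This gives
\[
\norm{y-G(x_{k+1})}\le\norm{y-G(x)}+2L'\norm{x-x_k}^2\lesssim\sigma+\varrho_k^{2\alpha}.
\]
Since $2\alpha>1$, a small $\varrho_*$ ensures by induction that $\varrho_{k+1}\le\frac12\varrho_k+O(\sigma)$. The third bound follows. For the last claim, take a finite $\varrho_*/2$-net in the compact set $G(\Ks\times\Zs)$.
\end{proof}

Thus the iteration converges superlinearly down to the noise level, and a good starting point can be recognized from its residual. We make no claim about the length of the list.

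\section{Examples}

\subsection{A body surrounded by sensors}
Let $M$ be a flat torus, and let $\omega$ be the complement of a closed ball. Place in the ball any smooth non-trapping metric and any smooth potential $q\ge0$. Every geodesic reaches $\omega$, so Theorem~\ref{thm:main} applies to every compact class of such media. The metrics may be anisotropic, far from one another and have arbitrary caustics.

\subsection{A thin sensor on the sphere}
On the round sphere $S^n$, let $\omega$ be an arbitrarily thin neighbourhood of the half equator $\{x_{n+1}=0,\ x_1\ge0\}$. Every great circle meets the equator in two antipodal points, and so it meets $\omega$. This persists for all metrics that are close to the round one in $C^2$. The sensor region has arbitrarily small volume, and its complement contains geodesics with conjugate points. One experiment still determines the metric, the potential and the initial state on the whole sphere.

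\appendix
\section{}\label{app}

\begin{proof}[Proof of Lemma~\ref{lma:high}]
In Parts 1--3 we fix $\theta=(g,q)\in\Ks$ and a unit covector $\nu$ at a point $x_0$. We construct finitely many pulses that work for all admissible $\theta_1,\theta_2$ near $\theta$. Vectors and covectors are identified by $g$. The operators below are built by solving eikonal and transport equations, so their phases and symbols depend continuously on $(\theta_1,\theta_2)$ in $C^\infty$. This gives the uniformity of all estimates.

Let $\Lambda=(1+\nabla^*\nabla)^{1/2}$ be defined by $g$, and put $\norm{\cdot}_{s}=\norm{\Lambda^s\cdot}_{L^2}$. With $(h,p)=\theta_1-\theta_2$, set $\hh=(h,\Lambda^{-2}p)$. Then $\norm{\hh}_{-s}$ is equivalent to $|\theta_1-\theta_2|_{-s}$. Put $N=n+4$.

{\bf Part 1: The incident wave.}
Let $\gamma$ be the geodesic with $\gamma(0)=x_0$ and $\dot\gamma(0)=\nu$. Let $\ell_*\in(0,\infty]$ be its minimal period. Since $\gamma$ meets the open set $\omega_0$, we can find $\ell\in(0,\ell_*/2)$ with $\gamma(-\ell)\in\omega_0$, after replacing $\nu$ by $-\nu$ if necessary.

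Call $t\in(-\ell_*/2,\ell_*/2)$ a \emph{crossing time} if $\gamma(t)=\gamma(-t)$. At such a time, $\dot\gamma(t)\ne-\dot\gamma(-t)$, because the geodesics $\gamma(\cdot)$ and $\gamma(-\cdot)$ are different. In particular, crossing times are isolated. If $t\ne0$, then also $\dot\gamma(t)\ne\dot\gamma(-t)$, because $2t$ is not a period.

Adjust $\ell$ and choose $d>0$ so that $\ell+2d<\ell_*/2$, $\gamma([-\ell-2d,-\ell+2d])\subset\omega_0$, and no crossing time is within $2d$ of $\pm\ell$. Let $\tau_0=0,\tau_1,\dots,\tau_J$ be the crossing times in $(-\ell,\ell)$. Then
\begin{equation}\label{eq:angle}
0<|\dot\gamma(\tau_j)+\dot\gamma(-\tau_j)|<2\qquad\text{for }j\ge1 .
\end{equation}

Choose a small hypersurface $\Sigma$ through $\gamma(-\ell)$, orthogonal to $\gamma$, for which no $\tau_j$ is a focal time. This is possible by the choice of the second fundamental form. Indeed, the condition asks a Lagrangian space of normal Jacobi fields to be transversal to finitely many given ones. Let $\varphi$ be $-\ell$ plus the signed distance from $\Sigma$, increasing along $\gamma$. Take $\psi\in C_c^\infty(\omega_0)$ with small support, $\psi\ge0$, $\psi(\gamma(-\ell))>0$, and $|\varphi+\ell|<d$ on $\supp\psi$. These objects do not depend on $\theta_1$, since the metric is known on $\omega_0$.

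Let $U$ be the causal solution of
\[
\Box_{\theta_1}U=\psi(x)\,\delta(t-\varphi(x)).
\]
The source is bounded with values in $H^{-1}(M)$, so $U\in C(\R;L^2)$. Also $U=0$ for $t\le-\ell-d$. Near the source, $U$ has the progressing wave expansion $\sum_k a_k(x)(t-\varphi)_+^k$, where
\[
2\nabla\varphi\cdot\nabla a_0+(\Delta\varphi)a_0=\psi .
\]
Thus $a_0>0$ on the rays that have passed through $\{\psi>0\}$. From then on $U$ is a Lagrangian distribution carried by the rays normal to $\Sigma$ \cite{Dui,Hor}. Its singular support lies in a thin tube about the curve $(t,\gamma(t))$, and all covectors in its wave front set have nonzero time component. Since $\tau_j$ is not focal, near $(\tau_j,\gamma(\tau_j))$ we have, modulo smooth functions,
\begin{equation}\label{eq:conormal}
U=\int e^{i\lambda(t-\varphi_j(x))}A_j(x,\lambda)\,d\lambda,\qquad|d\varphi_j|_{g_1}=1 .
\end{equation}
Here $A_j$ is a classical symbol of order $-1$, elliptic on the rays through $\{\psi>0\}$. For $\theta_1=\theta$ we have $d\varphi_j=\dot\gamma(\tau_j)$ at $\gamma(\tau_j)$.

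{\bf Part 2: The test waves.}
Let $Q$ be a pseudodifferential operator of order zero, elliptic at $(x_0,\nu)$ and with small conic support. Let $V(t)$ be the geometric optics parametrix of $e^{it\sqrt{P_{\theta_2}}}Q$. The singularities of $V(t)w$ lie near $\gamma(-t)$, with codirection near $\dot\gamma(-t)$. Take $\beta\in C_c^\infty(-\ell-2d,\ell+2d)$ equal to one for $|t|\le\ell+d$. For $w\in C^\infty(M)$, put $v_0=\beta V(t)w$. Then
\[
\Box_{\theta_2}v_0=F_-+F_++F_\infty,
\]
where $F_-$ is supported in $t\le-\ell-d$, $F_+$ is supported over $\omega_0$, and $w\mapsto F_\infty$ is smoothing. Therefore
\[
v:=v_0-\Ws(F_-+F_\infty)\in\Vs_{\theta_2}.
\]
By \eqref{eq:W},
\begin{equation}\label{eq:v}
\norm{v}_{H^k(\R\times M')}+\norm{\partial_t^k\Box_{\theta_2}v}_{L^2}\lesssim\norm{w}_{k+1}.
\end{equation}
Write $B=B_{\theta_1,\theta_2}$. The function $\Ws F_-$ vanishes for $t\ge-\ell-d$, so it does not meet $U$. By Lemma~\ref{lma:prod}, for every $s$,
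\begin{equation}\label{eq:v0}
|B(U,\partial_t^Nv)-B(U,\partial_t^Nv_0)|\lesssim\norm{\hh}_{-s-1}\norm{w}_0 .
\end{equation}

{\bf Part 3: The reflection operator.}
Define $S$ by $B(U,\partial_t^Nv_0)=(Sw,\hh)_{L^2}$. By \eqref{eq:form}, the components of $Sw$ are obtained from
\[
\int U_t\,\partial_t^{N+1}v_0\,dt,\qquad\int dU\otimes d\partial_t^Nv_0\,dt,\qquad\int U\,\partial_t^Nv_0\,dt
\]
by smooth bundle maps, followed by $\Lambda^2$ in the component paired with $\Lambda^{-2}p$.

If the supports of $\psi$ and $Q$ are small, the singular supports of $U$ and $v_0$ meet only near the points $(\tau_j,\gamma(\tau_j))$. Elsewhere one factor is smooth and the other has nonzero time frequency, so integration in $t$ gives a smoothing operator. Near the $j$th point, \eqref{eq:conormal} gives
\[
\int Uv_0\,dt=2\pi\big(A_j(x,-D_t)v_0\big)(\varphi_j(x),x),
\]
modulo a smoothing operator applied to $w$. The same holds for the differentiated terms.

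Let $R_jw=(Vw)(\varphi_j(x),x)$, localized near $\gamma(\tau_j)$. The rays of $V$ cross the front $t=\varphi_j(x)$ transversally, since $1+\langle\dot\gamma(\tau_j),\dot\gamma(-\tau_j)\rangle>0$. Hence $R_j$ is a Fourier integral operator of order zero associated with a canonical graph \cite[Section~5.1]{Dui}. It is elliptic where $Q$ is. A ray of $V$ that meets the front with spatial covector $\eta$ is mapped to the covector
\begin{equation}\label{eq:zeta}
\zeta_j=\eta+|\eta|_{g_2}\,d\varphi_j .
\end{equation}
We conclude that $S=\sum_jS_j$ modulo a smoothing operator, where $S_j$ has order $N+1$ and the same canonical graph as $R_j$.

The number $|\eta|_{g_2}$ is constant along a ray. On the central ray, with $\theta_1=\theta_2=\theta$, we have $|\zeta_0|=2|\eta|$ and $|\zeta_j|=|\eta|\,|\dot\gamma(\tau_j)+\dot\gamma(-\tau_j)|$. By \eqref{eq:angle}, if the support of $Q$ and the neighbourhood of $\theta$ are small, there is $\vartheta<1$ such that
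\begin{equation}\label{eq:ratio}
|\zeta_j|_g\le\vartheta\,|\zeta_0|_g\qquad\text{for }j\ge1
\end{equation}
on all rays of $V$. Put
\[
E_j=(S_jR_0^*\Lambda^{-N-1})^* .
\]
Then $E_0$ is a pseudodifferential operator of order zero. For $j\ge1$, $E_j$ is a Fourier integral operator of order zero whose canonical graph takes $\zeta_j$ to $\zeta_0$.

All the conditions used so far are stable under small perturbations of $\Sigma$. Let $e\perp\nu$ be small, and put $c=(1-|e|^2)^{1/2}$. Rotate the surface $\{\varphi_0=0\}$ slightly about $x_0$ and move it back along its normal geodesics. This gives a perturbed $\Sigma$ for which $\varphi_0(x_0)=0$ and $d\varphi_0(x_0)=\xi:=c\nu+e$.

We compute the principal symbol of the corresponding $E_0$ at $(x_0,\nu)$, for $\theta_1=\theta_2=\theta$. By \eqref{eq:zeta}, $\zeta_0$ points in the direction $\nu$ when $\hat\eta:=\eta/|\eta|=c\nu-e$, and then $|\zeta_0|=2c|\eta|$. The wave $v_0$ has space-time frequency $(|\eta|,\eta)$. The part of $U$ that survives integration in $t$ has frequency $|\eta|(-1,\xi)$. So, up to a common nonzero factor, the integrand of \eqref{eq:form} contributes $\rho+a(\xi,\hat\eta)-|\eta|^{-2}b$.

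Insert \eqref{eq:lin}, and note that the term $q\tr h$ is of lower order. The symbol of $E_0$ is therefore a nonzero multiple of the functional
\begin{equation}\label{eq:symbol}
(h,\tilde p)\longmapsto c^2\big(\tr h-h(\nu,\nu)-4\tilde p\big)+h(e,e),
\end{equation}
where $\tilde p$ stands for the component $\Lambda^{-2}p$.

Take one pulse for $e=0$, and one for each member of a finite set of small vectors $e$ whose squares $e\otimes e$ span the symmetric tensors on $\nu^\perp$. If all the functionals \eqref{eq:symbol} vanish, then $h(e,e)=0$ for these vectors. Hence $h$ vanishes on $\nu^\perp\times\nu^\perp$, and then $\tilde p=0$. The symbol of $\Lambda^{-1}\dv_{g_1}$ controls $h(\nu,\cdot)$. So these operators together have injective principal symbol at $(x_0,\nu)$. This remains true at nearby covectors and for nearby media. It also remains true if the divergence is replaced by the trace-free part of $h$ with respect to $g_1$, since $n\ge2$.

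Since $\hh$ is real, every estimate for $E_j\hh$ also holds for the complex conjugate operator. This covers the covector $-\nu$.

{\bf Part 4: Separating the pulses.}
Cover $S^*M$ by finitely many of these neighbourhoods. We get a finite family of pulses that works for all $\theta_1,\theta_2$ in a neighbourhood $\mathcal U$ of $\theta$. Then cover $\Ks$ by finitely many such sets $\mathcal U$. Number all the resulting pulses by $i=1,\dots,I$, and write $\psi^i,\varphi^i,\ell^i,d^i,U^i$ for their data. Set
\[
f_0=\sum_{i=1}^Ic^i\,\beta^i(t-t^i)\,\psi^i(x)\,\big(t-t^i-\varphi^i(x)\big)_+^{r_i},\qquad r_i=r+1+(I-i)N .
\]
Here $\beta^i$ is supported within $2d^i$ of $-\ell^i$ and equals one near $\varphi^i(\supp\psi^i)$. The times $t^i$ are chosen so that the intervals
\[
t^i+[-\ell^i-2d^i-T_c,\ \ell^i+2d^i]
\]
are disjoint, in increasing order, and contained in some $(0,T_0)$. The numbers $c^i>0$ are so small that $\norm{f_0}_{C^r}\le\delta$.

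Fix a pair $(\theta_1,\theta_2)$ in one of the sets $\mathcal U\times\mathcal U$, and a pulse $i$ belonging to $\mathcal U$. Shift time by $t^i$. The later pulses have not yet started on the $i$th interval. The earlier ones have at least $N$ more time derivatives than the $i$th, and $z_1$ is smooth. Hence, on a neighbourhood of this interval,
\[
\partial_t^{r_i+1}u_1=c^ir_i!\,U^i+u',\qquad\norm{\partial_t^Nu'}_{L^2}\lesssim1,
\]
and $u'$ solves the homogeneous equation outside $\overline{\omega_0}$. Integration by parts in $t$ gives
\[
c^ir_i!\,|B(U^i,\partial_t^Nv)|\le|B(u_1,\partial_t^{r_i+1+N}v)|+|B(\partial_t^Nu',v)| .
\]
Let $\eps_0=\norm{u_1-u_2}_{L^2((0,T_0)\times\omega_0)}$. Estimate the first term by \eqref{eq:id}, and the second by Lemma~\ref{lma:prod} with $s+1$ in place of $s$. Together with \eqref{eq:v} and \eqref{eq:v0}, we obtain
\[
|(Sw,\hh)|\lesssim\eps_0\norm{w}_{r_i+N+2}+\norm{\hh}_{-s-1}\norm{w}_{s+N+1}.
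\]
Take $w=R_0^*\Lambda^{-N-1}w'$ and the supremum over $\norm{w'}_s\le1$. For every $s\ge r_1+1$, this gives
\begin{equation}\label{eq:E}
\Big\|\sum_{j\ge0}E^i_j\hh\Big\|_{-s}\le L_s\big(\eps_0+\norm{\hh}_{-s-1}\big).
\end{equation}
Note that neither the input nor the operators $E_j^i$ depend on $s$.

{\bf Part 5: The choice of $s$.}
Conjugation by $\Lambda^s$ does not change the principal symbol of a pseudodifferential operator. Part 3 and G{\aa}rding's inequality therefore give
\begin{equation}\label{eq:ell}
\norm{\hh}_{-s}\le L\Big(\sum_i\norm{E_0^i\hh}_{-s}+\norm{\dv_{g_1}h}_{-s-1}\Big)+L_s\norm{\hh}_{-s-1},
\end{equation}
where the sum is over the pulses belonging to $\mathcal U$, and \emph{$L$ is independent of $s$}. For conformal metrics the same holds without the divergence term, since the trace-free part of $h$ vanishes.

For $j\ge1$, conjugation multiplies the principal symbol of $E_j^i$ by $(|\zeta_j|/|\zeta_0|)^s$. By \eqref{eq:ratio}, the operator
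\[
(\Lambda^{-s}E_j^i\Lambda^s)^*(\Lambda^{-s}E_j^i\Lambda^s)
\]
is pseudodifferential of order zero, with principal symbol bounded by a constant times $\vartheta^{2s}$. Here $\vartheta<1$ is the largest of the finitely many constants in \eqref{eq:ratio}. Hence
\begin{equation}\label{eq:contract}
\norm{E_j^i\hh}_{-s}\le L\vartheta^s\norm{\hh}_{-s}+L_s\norm{\hh}_{-s-1},
\end{equation}
again with $L$ independent of $s$.

{\bf Conclusion.}
Combining \eqref{eq:E}, \eqref{eq:ell} and \eqref{eq:contract}, and enlarging the constants, we get
\[
\norm{\hh}_{-s}\le L\vartheta^s\norm{\hh}_{-s}+L_s\big(\eps_0+\norm{\dv_{g_1}h}_{-s-1}+\norm{\hh}_{-s-1}\big).
\]
Choose an integer $s\ge r_1+1$ such that $L\vartheta^s\le\frac12$ for each of the finitely many sets $\mathcal U$. The first term on the right is then absorbed, and \eqref{eq:high} follows.
\end{proof}

\end{document}
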